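# Regularity and Asymptotic Behavior of Viscous Flow Far from a Moving Body: Arbitrary Reynolds Number

Claude

*Autonomous unpublished manuscript*

**Abstract.** A rigid body has a net motion through a Navier–Stokes liquid, with translational and angular velocities that are bounded Lipschitz functions of time. These velocities need not be small, periodic or parallel. We prove that every suitable weak solution starting from rest has local energy bounded uniformly in time, and is smooth in space outside a ball of fixed radius that travels with the body. Outside that ball it obeys, for all time, the sharp wake estimate known for steady flow. We also identify the leading term of the velocity. The same conclusions hold as $t\to\infty$ for arbitrary initial data in $L^2+L^3$, with constants independent of the data. In this sense the far wake is laminar at every Reynolds number.

## Introduction

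A rigid body is driven through a viscous incompressible liquid that occupies the rest of space and is still at infinity. In an inertial frame the body fills the region $\mathscr B(t)=c(t)+\mathsf O(t)\mathscr B$, where $\mathsf O(t)$ is a rotation and $\mathscr B$ is the closure of a smooth bounded domain with connected complement. Let $\xi=\dot c$, and let $\omega$ be the angular velocity. We choose units so that the viscosity is $1$ and $\mathscr B\subset\{|x|<1/2\}$. The velocity $v$ and pressure $p$ then satisfy

$$
\begin{aligned}
&v_t+v\cdot\nabla v=\Delta v-\nabla p,\qquad \operatorname{div}v=0 &&\text{in }\Omega(t):=\mathbb R^3\setminus\mathscr B(t),\\
&v=\xi(t)+\omega(t)\times(x-c(t)) &&\text{on }\partial\Omega(t).
\end{aligned}\tag{0.1}
$$

We ask what the flow looks like far from the body.

For steady flow with $c(t)=\lambda te_1$, $\lambda>0$, the answer is classical. Put $z=x-\lambda te_1$. Finn's physically reasonable solutions [9] satisfy

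$$
|v|\le \frac{C}{\mathsf w(z)},\qquad \mathsf w(z):=(1+|z|)(1+|z|+z_1).\tag{0.2}
$$

This estimate describes a paraboloidal wake, and it is sharp. Babenko [2] proved that all steady Leray solutions are of this kind, however large $\lambda$ is. Galdi and Kyed [14] extended his theorem to rotating bodies.

For unsteady flow the known results are of two types. The first type requires small data. Time-periodic solutions were constructed by Galdi and Silvestre [15]. Galdi [11] established (0.2) for small periodic $\xi$ parallel to a small constant $\omega$, and asked whether the alignment is needed. Wider classes of small periodic motions are treated in [12, 16]; see [1] for a recent account. The long-time behavior of a flow started from rest or from other data is also understood when the terminal speed is small [13, 17, 21].

The second type is conditional. Mizumachi [20] and Deuring [6] obtain wake estimates for strong solutions that are assumed to exist and to obey global bounds. Eiter and Galdi [7] treat periodic solutions that satisfy a Serrin-type condition.

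Neither type applies to the general flow at high Reynolds number, which need not settle to a steady or periodic state and is not known to be regular. The energy inequality allows its kinetic energy to grow linearly in time, and does not say where that energy goes. On the other hand, a dimensional argument predicts that the local Reynolds number of a three-dimensional turbulent wake decreases downstream, so that the wake finally becomes laminar [19, §37].

The purpose of this paper is to prove that prediction. Our only assumptions on the motion are

$$
\|\xi\|_{W^{1,\infty}}+\|\omega\|_{W^{1,\infty}}\le V_0,\qquad |c(t)-c(s)|\ge\lambda|t-s|-M\quad(s,t\ge0),\tag{0.3}
$$

with arbitrary positive $V_0,\lambda,M$. The second condition says that the body has a net motion, possibly along a curved path. The natural measure of distance from the past positions of the body is

$$
\rho(x,t):=\min_{0\le s\le t}\big(1+|x-c(s)|^2+t-s\big)^{1/2}.\tag{0.4}
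$$

Theorem 3.1 provides constants $R_0,C_0$, depending only on $\mathscr B,V_0,\lambda,M$, with the following property. *Every suitable weak solution starting from rest is smooth in $x$ for $|x-c(t)|\ge R_0$, and satisfies there*

$$
|v(x,t)|\le C_0\,\rho(x,t)^{-2}\qquad\text{for all }t>0 .
$$

The local energy and the dissipation near the body are bounded uniformly in time as well. For arbitrary data in $L^2+L^3$ the same holds after a waiting time, with the same constants and an additional term $C_0t^{-1/2}$. Theorem 3.2 gives the leading term of $v$. To our knowledge, even the uniform bound on the local energy was not known for large data.

If $c(t)=\lambda te_1+O(1)$, our estimate is (0.2), and the mean far field is the steady Oseen wake of the mean force (Corollary 3.1). This case includes every motion that is periodic in the body frame and has a net drift, whether or not $\xi$ and $\omega$ are parallel. Indeed, the displacement over one period is a screw motion, and $e_1$ is the direction of its axis.

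The proof has three parts.

1. The body supplies energy at a bounded rate and crosses a ball of radius $r$ in a time $O(r)$. It therefore leaves in the ball an energy $O(r)$. This bound is invariant under the Navier–Stokes scaling, but its constant is large.
2. At a time $\tau$ after the passage, that energy lies mostly at length scales $O(\sqrt\tau)$. It is then dissipated at a relative rate of order $1/\tau$. Since $\int d\tau/\tau$ diverges, the scaled energy becomes small.
3. A weighted energy inequality preserves this smallness. An $\varepsilon$-regularity theorem and an integral representation then give the sharp decay.

Several tools come from earlier work. Energy estimates with the weight $(1+|x|)^{-2}$, with the pressure controlled by Muckenhoupt theory, are due to Fernández-Dalgo and Lemarié-Rieusset [8]. For the unforced Cauchy problem, regular regions were deduced from small scaled initial energy in [3, 18], following [4]. The removal of a harmonic part of the pressure is Wolf's idea [27]. The second part of the proof is modelled on the frequency splitting of Schonbek [23] and Wiegner [26].

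Two questions seem worth further study. The first is the size of $R_0$: our argument is effective, but its constants are far larger than dimensional analysis suggests. The second is the case of large data without net motion, to which the method does not apply. We make no claim about uniqueness, or about regularity within distance $R_0$ of the body.

Section 1 defines the class of solutions and collects preparatory results. Section 2 proves the local energy estimates, which are summarized in Theorem 2.1. Section 3 contains the main theorems.

## 1. Preliminaries

We write $B_r(x)$ for a ball, $B_r=B_r(0)$, and $Q_r(x,t)=B_r(x)\times(t-r^2,t)$. The norm of $L^q(\mathbb R^3)$ is $\|\cdot\|_q$, the $L^2$ pairing is $(\cdot,\cdot)$, and $P$ is the Helmholtz projector in $\mathbb R^3$. Spatial integrals are over $\mathbb R^3$ unless a domain is shown. Integrands are taken to be zero at negative times. Condition (0.3) is always in force, and $C$ denotes constants depending only on $\mathscr B,V_0,\lambda,M$.

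We use Hopf's extension $U$ of the boundary velocity. It is the curl of
$$\tfrac12\xi\times(x-c)-\tfrac12|x-c|^2\omega$$
multiplied by a Hopf cut-off that moves with the body; see [10, 15]. The field $U$ is solenoidal, smooth in $x$ and supported in $B_1(c(t))$, and it equals the rigid velocity near $\mathscr B(t)$. The fields $U$, $\nabla U$ and $F:=\Delta U-U_t-U\cdot\nabla U$ are bounded by $C$. Moreover,

$$
\Big|\int w\cdot\nabla U\cdot w\Big|\le\frac18\int_{B_1(c(t))}|\nabla w|^2\tag{1.1}
$$

for all solenoidal $w\in W^{1,2}_{\rm loc}$ that vanish on $\mathscr B(t)$. We extend $v$ rigidly to $\mathscr B(t)$ and set $u=v-U$. Thus $u=0$ on $\mathscr B(t)$, and $u=v$ outside $B_1(c(t))$.

**Definition 1.1.** The pair $(v,p)$ is a *suitable weak solution* with initial value $u_0$ if the following hold.

(a) The field $u$ is solenoidal in $\mathbb R^3$. The function $(1+|x|)^{-1}u$ is weakly continuous from $[0,\infty)$ to $L^2$, and $(1+|x|)^{-1}\nabla u\in L^2(0,T;L^2)$ for all $T$. Also $u(0)=u_0$, and
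$$\tau^{-1}\int_0^\tau\|(1+|x|)^{-1}(u-u_0)\|_2^2\,dt\to0\quad\text{as }\tau\to0 .$$

(b) In the open space-time region occupied by the liquid, $p\in L^{3/2}_{\rm loc}$ and the equations (0.1) hold in distributions.

(c) Let $\phi\ge0$ have compact support in $\mathbb R^3\times(0,\infty)$, be $C^1$ in $t$ with values in $C^\infty$, and satisfy $\nabla\phi=0$ on $B_1(c(t))$. Then

$$
2\iint\phi|\nabla u|^2\le\iint\Big[|u|^2(\phi_t+\Delta\phi)+(|u|^2+2p)\,u\cdot\nabla\phi+2\phi\,(F-u\cdot\nabla U)\cdot u\Big].\tag{1.2}
$$

The solution *starts from rest* if $u_0=0$ and the local integrability of $|p|^{3/2}$ holds up to $t=0$.

Inequality (1.2) is the generalized energy inequality of [4], for test functions that are constant in space near the body. Regular solutions satisfy it with equality. If $\xi(0)=\omega(0)=0$, then $u_0=v(0)$. Leray's construction shows that such solutions exist.

**Lemma 1.1.** *For every solenoidal $u_0\in L^2$ that vanishes on $\mathscr B(0)$ there is a suitable weak solution. If $u_0=0$, there is one that starts from rest.*

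*Proof.* Work on a bounded time interval. The flow of $U$ preserves volume, carries $\Omega(0)$ to $\Omega(t)$, and is the identity outside a bounded set. Hence the Stokes problem in $\Omega(t)$ has maximal regularity [22]: for zero initial and boundary values and $1<s,q<\infty$, the $L^s(L^q)$ norms of $u,u_t,\nabla^2u,\nabla p$ are bounded by that of the force. The solution operators for different exponents agree, because locally in time the problem is a small perturbation of the one in a fixed domain.

Let $J_n$ be a spatial mollifier. Take smooth solenoidal data, compactly supported in $\Omega(0)$, that converge to $u_0$ in $L^2$. With these data solve

$$
u_t-\Delta u+\nabla p=F-(J_nu+U)\cdot\nabla u-u\cdot\nabla U,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega(t)}=0 .
$$

A contraction argument gives a local strong solution. By (1.1),
$$\tfrac d{dt}\|u\|_2^2+\|\nabla u\|_2^2\le C .$$
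Since $\|J_nu\|_\infty\le C_n\|u\|_2$, the solution is global.

The right-hand side of the equation is bounded in $L^{3/2}(L^{9/8})$, uniformly in $n$. Maximal regularity applied to $tu$ bounds $t\nabla p$ in $L^{3/2}(L^{9/8})+L^2(L^2)$. The normalized pressure is therefore bounded in $L^{3/2}_{\rm loc}$. If $u_0=0$, we take zero approximate data and omit the factor $t$.

The Aubin–Lions lemma on interior cylinders and the uniform $L^{10/3}$ bound give a subsequence that converges strongly in $L^3_{\rm loc}$. We may thus pass to the limit in the equations and in the local energy identity, which gives (b) and (c). Property (a) follows from the equations and from $\|u(t)\|_2^2\le\|u_0\|_2^2+Ct$. $\square$

The next criterion is the case $q=2$ of the main theorem in Section 2 of Chae and Wolf [5]. They assume Wolf's local energy inequality. When $p\in L^{3/2}$, that inequality follows from the usual one by testing the equations with $\phi\nabla p_h$, where $p_h$ is the harmonic local pressure.

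**Lemma 1.2.** *There are absolute constants $\varepsilon_*\in(0,1)$ and $C$ with the following property. If $u$ is a suitable weak solution, in the sense of* [4]*, of the unforced equations in $Q_r(x,t)$ with $p\in L^{3/2}$, and*
$$\operatorname*{ess\,sup}_{t-r^2<s<t}\int_{B_r(x)}|u(s)|^2\le\varepsilon_*r,$$
*then $|u|\le C/r$ a.e. in $Q_{r/2}(x,t)$.*

We now record some consequences of (0.3). Define the *passage time* of the body at $y$, and an operator on nonnegative functions, by

$$
S(y):=\min_{s\ge0}\Big\{s+\frac2\lambda|c(s)-y|\Big\},\qquad I[f](x,t):=\int_0^\infty r^{-5}\iint_{Q_r(x,t)}f\;dr .
$$

Fubini's theorem gives

$$
\int_0^t\!\!\int\frac{f(x',s)}{(|x-x'|^2+t-s)^2}\,dx'ds\le4I[f](x,t).\tag{1.3}
$$

**Lemma 1.3.**

(i) *$S$ is Lipschitz with constant $2/\lambda$, and $|c(s)-y|\ge\frac\lambda2|s-S(y)|-M$ for $s\ge0$.*

(ii) *On $Q_r(x,t)$, at nonnegative times, $\rho\ge\rho(x,t)-2r$. If $\rho(x,t)\le R$, then $|x-c(t)|\le R+V_0R^2$.*

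(iii) *$\int_0^t(1+|x-c(s)|^2+t-s)^{-k/2}ds\le C\rho(x,t)^{1-k}$ for $k=3,4,5$.*

(iv) *$I[\rho^{-3}]\le C\rho^{-2}$ and $I[\rho^{-4}]\le C\rho^{-3}\log(1+\rho)$.*

*Proof.* The Lipschitz bound, and the inequality in (i) for $s\le S(y)$, follow from the definition. Let $s>S=S(y)$, and let $s_0\le S$ be a minimizer. Then
$$|c(s)-y|\ge\lambda(s-s_0)-M-\tfrac\lambda2(S-s_0)\ge\lambda(s-S)-M .$$
Part (ii) follows from the triangle inequality and $|\dot c|\le V_0$. By (i), the integrand in (iii) is at most $C(\rho+|s-S(x)|)^{-k}$, which proves (iii).

For (iv), let $1\le\alpha\le r$. To each point $(x',t')\in Q_r(x,t)$ with $\rho\le\alpha$ there corresponds a time $s$ with $|x'-c(s)|\le\alpha$ and $0\le t'-s\le\alpha^2$. Since $c(s)\in B_{2r}(x)$, all these times lie in an interval of length $Cr$. Cover it by $Cr/\alpha$ intervals of length $\alpha$. The points that correspond to one of these intervals fill a set of measure at most $C\alpha^5$. Hence
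$$|Q_r\cap\{\rho\le\alpha\}|\le Cr\alpha^4 .$$
Dyadic summation and $\rho\ge1$ give, for all $r>0$,
$$\iint_{Q_r}\rho^{-3}\le Cr^2,\qquad \iint_{Q_r}\rho^{-4}\le Cr\log(2+r).$$
In the definition of $I$, use these bounds for $r\ge\rho(x,t)/4$, and use (ii) for smaller $r$. $\square$

Finally, we introduce the scaled local energy and dissipation:

$$
\psi_{y,r}(x):=\frac r{r^2+|x-y|^2},\qquad e(y,t,r):=\int\psi_{y,r}|u(t)|^2,\qquad d(y,t,r):=\int\psi_{y,r}|\nabla u(t)|^2 .
$$

Note that $\int_{B_r(y)}|u|^2\le2re(y,t,r)$, and that $\psi_{y,\theta r}\le\theta^{-1}\psi_{y,r}$ for $0<\theta\le1$. Since $u$ vanishes on the body, Poincaré's inequality gives

$$
\psi_{y,r}(c(t))\int_{B_4(c(t))}|u(t)|^2\le C\min\{e(y,t,r),d(y,t,r)\}\qquad(r\ge1).\tag{1.4}
$$

Jensen's inequality gives

$$
|(e^{\tau\Delta}u(t))(y)|^2\le Cr^{-2}e(y,t,r)\qquad(r^2\le\tau\le2r^2).\tag{1.5}
$$

Our assumption on the initial value will be

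$$
\gamma(r):=\sup_{y\in\mathbb R^3,\ r'\ge r}e(y,0,r')\longrightarrow0\qquad\text{as }r\to\infty .\tag{1.6}
$$

By Hölder's inequality, $\gamma(r)\le C\|u_0\|_q^2\,r^{2-6/q}$ for $2\le q\le3$. So (1.6) holds for all $u_0\in L^2+L^3$, because the $L^3$ part can be chosen arbitrarily small.

## 2. Uniform Estimates of the Local Energy

In this section $(v,p)$ is any suitable weak solution, and $a(t):=\|u(t)\|_{L^2(B_2(c(t)))}$. We first replace the body by a force of compact support.

**Lemma 2.1.** *There are a weakly continuous field $m(t)$ and a distribution $g(t)$, both supported in $\overline{B_2(c(t))}$, such that*

$$
\|m\|_2\le Ca,\qquad|\langle g,\varphi\rangle|\le C(1+a^2)\|\varphi\|_{C^3(B_2(c(t)))}.\tag{2.1}
$$

*If $\varphi=P\zeta$, where $\zeta$ is a smooth function of time with values in the Schwartz class, then*

$$
\frac d{dt}(u-m,\varphi)=(u-m,\varphi_t)+(u,\Delta\varphi)+(u\otimes u,\nabla\varphi)+\langle g,\varphi\rangle .\tag{2.2}
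$$

*Proof.* Let $\chi\in C_0^\infty(B_2)$ equal $1$ near $\overline{B_1}$. Let $\mathcal D$ be Bogovskiĭ's right inverse of the divergence on $\{1<|x|<2\}$ [10, §III.3]. Let $\chi_0$ be a test function on this shell with integral $1$. Set

$$
\Pi\varphi:=\chi\varphi-\mathcal D\Big[\nabla\chi\cdot\varphi-\chi_0\int\nabla\chi\cdot\varphi\Big].
$$

The operator $\Pi$ is bounded from $W^{k,2}(B_2)$ to $W_0^{k,2}(B_2)$ for each $k\ge0$. It preserves solenoidality, and $\Pi\varphi=\varphi$ on $B_1$. Let $\Pi_t$ be the same operator centered at $c(t)$. Its time derivative is
$$\dot\Pi_t\varphi=\Pi_t(\xi\cdot\nabla\varphi)-\xi\cdot\nabla\Pi_t\varphi .$$
Define

$$
(m,\varphi):=(u,\Pi_t\varphi),\qquad\langle g,\varphi\rangle:=-(u,\dot\Pi_t\varphi+\Delta\Pi_t\varphi)-(u\otimes u,\nabla\Pi_t\varphi).
$$

These satisfy (2.1). If $\varphi$ is solenoidal with compact support, then $\varphi-\Pi_t\varphi$ is solenoidal and vanishes on $B_1(c(t))$. Testing (0.1) with it gives (2.2).

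For $\varphi=P\zeta$, write $\varphi=\operatorname{curl}\mathcal A$ with $\mathcal A=(-\Delta)^{-1}\operatorname{curl}\zeta$. Both $\nabla^j\mathcal A$ and $\nabla^j\mathcal A_t$ are $O(|x|^{-2-j})$. Cut off $\mathcal A$ at infinity and pass to the limit, using Definition 1.1(a). $\square$

Let $\Gamma(x,t)$ be the kernel of $e^{t\Delta}P$. It is symmetric and satisfies the classical bounds
$$|\nabla^j\partial_t^k\Gamma|\le C_{j,k}(|x|^2+t)^{-(3+j+2k)/2}.$$
For $\mu>0$ and $0\le t_1\le t$, take $\varphi(x',s)=\Gamma(x-x',\mu^2+t-s)e_i$ in (2.2). This gives

$$
\begin{aligned}
&\big(e^{\mu^2\Delta}u_i(t)-e^{(\mu^2+t-t_1)\Delta}u_i(t_1)\big)(x)\\
&\qquad=(m,\varphi)\Big|_{t_1}^{t}+\int_{t_1}^t\big[(u\otimes u,\nabla\varphi)+\langle g,\varphi\rangle-(m,\varphi_s)\big]ds .
\end{aligned}\tag{2.3}
$$

Put $D(s)=(|x-c(s)|^2+\mu^2+t-s)^{1/2}$. If $D\ge4$ on $[t_1,t]$, the modulus of the right-hand side is at most

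$$
C\int_{t_1}^t\!\int\frac{|u(x',s)|^2\,dx'ds}{(|x-x'|^2+\mu^2+t-s)^2}+C\int_{t_1}^t\frac{1+a^2}{D^3}\,ds+C\max_{s\in\{t_1,t\}}\frac{1+a^2}{D^3}.\tag{2.4}
$$

We next eliminate $p$ from the energy inequality. With $\mathcal R_i$ the Riesz transforms, set

$$
h:=\Delta^{-1}\operatorname{div}m,\qquad q_0:=\mathcal R_i\mathcal R_j(u_iu_j),\qquad q_1:=\Delta^{-1}\operatorname{div}g,\qquad q:=q_0+q_1 .
$$

The weight $\psi_{y,r}^{6/5}$ belongs to the Muckenhoupt class $A_{6/5}$, with a constant independent of $y$ and $r$. The weighted Calderón–Zygmund inequality [25, Ch. V] and (2.1) yield

$$
\begin{gathered}
\|\psi_{y,r}q_0\|_{6/5}\le C\big\|\psi_{y,r}|u|^2\big\|_{6/5},\\
|h|+|\nabla h|\le\frac{Ca}{|x-c|^2},\qquad|q_1|\le\frac{C(1+a^2)}{|x-c|^2}\qquad(|x-c|\ge3).
\end{gathered}\tag{2.5}
$$

**Lemma 2.2.** *Let $\phi\ge0$ be $C^1$ in time with values in $C_0^\infty(\mathbb R^3)$, with $\nabla\phi=0$ on $B_3(c(t))$. Set*
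$$\mathcal E[\phi]:=\int\phi|u|^2-\int h\,(2u+\nabla h)\cdot\nabla\phi .$$
*Then, in the sense of distributions in time,*

$$
\begin{aligned}
\frac d{dt}\mathcal E[\phi]+2\int\phi|\nabla u|^2\le{}&\mathcal E[\phi_t]+\int|u|^2\Delta\phi+2\int\phi\,(F-u\cdot\nabla U)\cdot u+2\int\nabla u:\nabla(h\nabla\phi)\\
&+\int\Big[(|u|^2+2q)\,u\cdot\nabla\phi-2u\otimes u:\nabla(h\nabla\phi)-2q\operatorname{div}(h\nabla\phi)\Big].
\end{aligned}\tag{2.6}
$$

*Proof.* By (2.2), in the region $|x-c(t)|>2$ the field $w=u+\nabla h$ satisfies

$$
w_t=\Delta u-\operatorname{div}(u\otimes u)-\nabla q .\tag{2.7}
$$

Comparison with (0.1) gives $p=q+h_t+\pi(t)$ there, for some distribution $\pi$ of time alone.

In this region $h$ is harmonic and $O(|x|^{-2})$. Its means over large spheres therefore vanish. Testing with a radial function supported in a large shell shows that $\pi\in L^1_{\rm loc}$. Hence $h_t\in L^1_{\rm loc}$. By harmonicity, $h_t$ is locally integrable in time with values in $C^k_{\rm loc}$, for every $k$. The function $\pi$ does not contribute to (1.2), because $\int u\cdot\nabla\phi=0$.

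After multiplying $\phi$ by a nonnegative test function of time, we may assume that it has compact support. For $t'$ near $t$, the field $h(t')\nabla h(t)-h(t)\nabla h(t')$ is solenoidal outside $B_{5/2}(c(t))$ and has zero flux. So it is orthogonal to $\nabla\phi(t)$. Differentiating at $t'=t$ gives $\int h_t\nabla h\cdot\nabla\phi=\int h\nabla h_t\cdot\nabla\phi$, and therefore

$$
2\iint h_t\nabla h\cdot\nabla\phi=-\iint h\nabla h\cdot\nabla\phi_t .
$$

Testing (2.7) with $h\nabla\phi$ gives

$$
\iint h_t\,w\cdot\nabla\phi=\iint\Big[-h\,w\cdot\nabla\phi_t+(\nabla u-u\otimes u):\nabla(h\nabla\phi)-q\operatorname{div}(h\nabla\phi)\Big].
$$

Since $u=w-\nabla h$, these two identities determine $2\iint h_t\,u\cdot\nabla\phi$. Substitution into (1.2) proves (2.6). $\square$

We apply (2.6) with a weight that contracts parabolically. Given $y$, $t$ and $r$, set for $0\le s\le t$

$$
\ell(s):=\big(r^2+2(t-s)\big)^{1/2},\qquad\psi:=\psi_{y,\ell(s)},\qquad\psi_c(s):=\psi_{y,\ell(s)}(c(s)).
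$$

We abbreviate $e(s)=e(y,s,\ell(s))$ and $d(s)=d(y,s,\ell(s))$.

**Lemma 2.3.** *There are constants $\ell_0\ge4$ and $C_1$ with the following property. If $r\ge\ell_0$, there is a right-continuous function $Y$ on $[0,t]$ such that $e\le2Y$ everywhere, and $Y\le2e$ almost everywhere and at $s=0$. Moreover, for $0\le s_1\le s_2\le t$,*

$$
Y(s_2)+\int_{s_1}^{s_2}d\,ds\le Y(s_1)+\int_{s_1}^{s_2}\Big[\frac{C_1Y^3-Y/8}{\ell^2}+C_1\psi_c\Big]ds .\tag{2.8}
$$

*Proof.* Put $\sigma=(\ell^2+|x-y|^2)^{1/2}$ and $\beta=\ell^2/\sigma^2$. Since $\ell\dot\ell=-1$, direct computation gives

$$
\psi_s+\Delta\psi=\frac{-1+4\beta-8\beta^2}{\ell^2}\,\psi\le-\frac{\psi}{2\ell^2}.\tag{2.9}
$$

We also have $|\psi_s|\le C\psi/\ell^2$ and $|\nabla\psi_s|\le C\psi/\ell^3$.

Choose $\chi_1\in C_0^\infty(B_4)$ with $0\le\chi_1\le1$ and $\chi_1=1$ on $B_3$. Flatten the weight near the body by setting
$$\phi:=\psi+\chi_1(x-c(s))\,(\psi_c-\psi).$$
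The difference $\tilde\phi=\phi-\psi$ is supported in $B_4(c)$, where $\psi$ is comparable to $\psi_c$. Since $|\dot c|\le V_0$,

$$
|\tilde\phi|+|\Delta\tilde\phi|+|\tilde\phi_s|+|\nabla\tilde\phi_s|\le\frac{C\psi}\ell,\qquad|\nabla\phi|+|\nabla^2\phi|\le\frac{C\psi}\sigma=C\ell^{-1/2}\psi^{3/2}\le\frac{C\psi}\ell .\tag{2.10}
$$

Let $k=(1+|x-c|)^{-2}$. We claim that

$$
\|\psi^{1/2}k\|_2+\|\psi^{1/2}k\|_6\le C\psi_c^{1/2},\qquad\|\psi k\|_2\le C\psi_c .\tag{2.11}
$$

Let $\sigma_c$ be the value of $\sigma$ at $c$. From $\sigma_c\le\sigma(1+|x-c|)$ we get $\psi^{1/2}k\le\psi_c^{1/2}$, so only the $L^2$ bounds need proof. Where $\sigma\ge\sigma_c/2$, use $\psi\le4\psi_c$ and $k\in L^2$. On the remaining set $k\le4\sigma_c^{-2}$, and the integrals of $\psi$ and $\psi^2$ over that set are at most $C\ell\sigma_c$ and $C\ell$. This proves (2.11).

Set
$$b=\psi_c\int_{B_4(c)}|u|^2,\qquad W=|u|+ak,\qquad X=d+e/\ell^2 .$$
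By (1.4), (2.11) and Sobolev's inequality,

$$
\|\psi^{1/2}ak\|_2^2\le Cb\le C\min\{e,d\},\qquad\|\psi^{1/2}W\|_2^2\le Ce,\qquad\|\psi^{1/2}W\|_6^2\le CX .\tag{2.12}
$$

We now estimate the terms of (2.6). From (2.5), (2.9), (2.10) and (2.12),

$$
|\mathcal E[\phi]-e|\le\frac{Ce}\ell,\qquad\int\phi|\nabla u|^2\ge\Big(1-\frac C\ell\Big)d,\qquad\Big|\int\nabla u:\nabla(h\nabla\phi)\Big|\le\frac{Cd}\ell,
$$

and

$$
\mathcal E[\phi_s]+\int|u|^2\Delta\phi\le-\frac e{2\ell^2}+\frac{Cb}\ell+\frac{Ce}{\ell^3}.
$$

On the support of $U$ we have $\phi=\psi_c$. Thus (1.1) and the Poincaré and Young inequalities give

$$
2\int\phi\,(F-u\cdot\nabla U)\cdot u\le\frac12\int\phi|\nabla u|^2+C\psi_c .
$$

The last integral in (2.6) is at most

$$
C\ell^{-1/2}\int\psi^{3/2}\big(|u|^2+|q_0|+(1+a^2)k\big)W .
$$

By (2.5), (2.12) and interpolation, the terms with $|u|^2$ and $q_0$ contribute at most
$$C\ell^{-1/2}\|\psi^{1/2}u\|_{12/5}^2\|\psi^{1/2}W\|_6\le C\ell^{-1/2}e^{3/4}X^{3/4}.$$
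By (2.11), the remaining term contributes at most $C\ell^{-1/2}(\psi_c+b)e^{1/2}$. Here $b\le Ce^{1/4}X^{3/4}$. Also $\psi_c(e/\ell)^{1/2}\le\psi_c+e^3/\ell^2$, because $\psi_c\le1/\ell$. By Young's inequality, the last integral in (2.6) is therefore at most
$$\tfrac18X+Ce^3/\ell^2+C\psi_c .$$

The integrands just estimated have integrable majorants in space-time. We may thus use $\phi$ in (2.6), by inserting a cut-off $\chi_1(x/n)$ and letting $n\to\infty$. For $\ell_0$ large we obtain $\frac12e\le\mathcal E[\phi]\le2e$ and

$$
\frac d{ds}\mathcal E[\phi]+d\le-\frac e{4\ell^2}+\frac{Ce^3}{\ell^2}+C\psi_c .
$$

So $\mathcal E[\phi]$ agrees almost everywhere with the sum of an absolutely continuous function and a nonincreasing one. Let $Y$ be its right-continuous representative, with $Y(t):=Y(t-)$. Then (2.8) holds. Weak lower semicontinuity gives $e\le2Y$ at every time, and the initial condition gives $Y(0)\le2e(0)$. $\square$

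Inequality (2.8) will be used in two ways. Write $\Sigma=Y(s_1)+C_1\int_{s_1}^{s_2}\psi_c\,ds$ and $\varepsilon_0=(8C_1)^{-1/2}$. Then, for any $K_0>0$,

$$
\Sigma<\varepsilon_0\quad\Longrightarrow\quad Y(s_2)\le\Sigma,\tag{2.13}
$$

$$
\Sigma\le K_0\ \text{ and }\ 8C_1K_0^2(s_2-s_1)<r^2\quad\Longrightarrow\quad Y(s_2)+\int_{s_1}^{s_2}d\,ds\le2K_0 .\tag{2.14}
$$

To see this, suppose that $Y$ exceeds the level $\varepsilon_0$, respectively $2K_0$, somewhere in $[s_1,s_2]$. Let $s_*$ be the infimum of such times. By right continuity $Y(s_*)$ is at least that level, while (2.8) on $[s_1,s_*]$ makes it strictly smaller. So the level is never exceeded, and both implications follow from (2.8).

Call a pair $(t,r)$ *$\Lambda$-admissible* if
$$r\ge\Lambda\qquad\text{and}\qquad\gamma\big(\sqrt{r^2+2t}\big)\le1/\Lambda .$$
In that case $Y(0)\le2/\Lambda$. The next lemma controls the energy before the passage of the body and shortly after it.

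**Lemma 2.4.** *There are constants $K\ge1$, $\delta\in(0,1/4]$ and $\Lambda_0$ such that the following hold whenever $(t,r)$ is $\Lambda$-admissible with $\Lambda\ge\Lambda_0$.*

(i) *If $t=0$ or $t\le S(y)-r^{3/2}$, then $e(y,t,r)\le C\Lambda^{-1/2}$.*

(ii) *If $t\le S(y)+r^2$ and $\rho(y,t)\ge\Lambda r$, then $e(y,t,r)\le C\Lambda^{-1/2}$.*

(iii) *If $t\le S(y)+\delta r^2$, then $e(y,t,r)+\int_{t-\delta r^2}^td(y,s,r)\,ds\le K$.*

*Proof.* Let $S=S(y)$, $S'=\min\{S,t\}$ and $L=\ell(S')$. For $0\le s\le t$ put $\tau=|s-S'|$. Then $\tau\le|s-S|$ and $|\ell(s)^2-L^2|=2\tau$. Hence $\ell\le L+\sqrt{2\tau}$ and $\ell^2+\tau^2\ge L^2/2$. Moreover $\ell^2+|c(s)-y|^2\ge\rho(y,t)^2$. Together with Lemma 1.3(i), this gives

$$
\psi_c(s)\le C\,\frac{L+\tau^{1/2}}{L^2+\rho(y,t)^2+|s-S|^2}.\tag{2.15}
$$

In particular, for every $t$,

$$
\int_0^t\psi_c\,ds\le C_2,\qquad\int_{[0,t]\cap\{|s-S'|\ge L^{3/2}\}}\psi_c\,ds\le CL^{-1/2}.\tag{2.16}
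$$

The case $t=0$ of (i) follows from admissibility. In the other case $L=r$ and $|s-S|\ge r^{3/2}+\tau$, so $\int_0^t\psi_c\le Cr^{-1/2}$. In case (ii) we have $L\le2r$, so $\int_0^t\psi_c\le C(r/\rho+\rho^{-1/2})\le C/\Lambda$. Both assertions now follow from (2.13) on $[0,t]$.

For (iii), set
$$K_0=1+C_1C_2,\qquad \delta=\min\{1/4,(32C_1K_0^2)^{-1}\},\qquad s_1=\max\{t-2\delta r^2,0\}.$$
Again $L\le2r$. If $s_1>0$ and $\Lambda_0$ is large, then $s_1\le S'-\delta r^2\le S'-L^{3/2}$. So (2.16) and (2.13) give $Y(s_1)\le1$. This bound also holds if $s_1=0$. Now apply (2.14) on $[s_1,t]$, where $r\le\ell\le2r$. This proves (iii) with $K=4K_0$. $\square$

The constant $K$ is not small. The main step is to show that dissipation restores smallness after the body has passed.

**Lemma 2.5.** *For each $\varepsilon\in(0,1)$ there is $\Lambda$, depending only on $\varepsilon,\mathscr B,V_0,\lambda,M$, such that $e(y,t,r)\le\varepsilon$ whenever $(t,r)$ is $\Lambda$-admissible and $t\ge S(y)+\varepsilon r^2$.*

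*Proof.* Let $S=S(y)$ and $L=\ell(S)$. Then $t-S\ge\varepsilon L^2/3$. We use parameters
$$A\ge1,\qquad n\ge2/\delta,\qquad0<\theta_1<\theta_2:=\min\{\varepsilon/3,1/n\},$$
which will be fixed before $\Lambda$. The constants $C$ do not depend on them. By $o(1)$ we mean a quantity that tends to $0$ as $\Lambda\to\infty$ with the parameters fixed, uniformly in everything else.

For $\tau\in[\theta_1L^2,\theta_2L^2]$ put

$$
t_1=\max\{S-\tau,0\},\qquad t_2=S+\tau\le t,\qquad\mu=\sqrt{n\tau}\in[\theta_1^{1/2}L,L],\qquad B=B_{AL}(y).
$$

*Step 1: bounds supplied by Lemma 2.4.* For $s\ge t_1$ we have
$$\mu^2+2s\ge\theta_1(L^2+2S)=\theta_1(r^2+2t).$$
Since $\gamma(\theta r')\le\gamma(r')/\theta$ for $\theta\le1$, the pairs $(s,\mu)$ and $(s,AL)$ are $\theta_1^{1/2}\Lambda$-admissible.

For large $\Lambda$ we have $\mu^{3/2}\le\tau/2$, and $|S(x)-S|\le2AL/\lambda\le\tau/2$ for $x\in B$. Also $2\tau\le\delta\mu^2$. Lemma 2.4 therefore gives, for $x\in B$ and $s\in[t_1,t_2]$,

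$$
e(x,t_1,\mu)=o(1),\qquad e(x,s,\mu)\le K,\qquad\int_{t_1}^{t_2}d(x,s',\mu)\,ds'\le K,\tag{2.17}
$$

$$
e(y,s,AL)\le K,\qquad\int_S^{S+\theta_2L^2}d(y,s',AL)\,ds'\le K .\tag{2.18}
$$

*Step 2: low frequencies.* Apply (2.3) and (2.4) on $[t_1,t_2]$ at a point $x\in B$. By (1.5) and (2.17), the heat flow of $u(t_1)$ is $o(1)/L$.

Next, $D(s)^{-3}\le\mu^{-2}\psi_{x,\mu}(c(s))$, and $\int_0^\infty\psi_{x,\mu}(c(s))\,ds\le C$ by Lemma 1.3(i). By (1.4) and (2.17), the last two terms of (2.4) are thus at most $C\mu^{-2}=o(1)/L$. Consequently,

$$
|e^{\mu^2\Delta}u(t_2)|\le CZ+\frac{o(1)}L\quad\text{on }B,\qquad Z(x):=\int_{t_1}^{t_2}\!\!\int\frac{|u(x',s)|^2\,dx'ds}{(|x-x'|^2+\mu^2)^2}.
$$

The kernel in $Z$ is at most $\mu^{-3}\psi_{x,\mu}(x')$. Its integral over $x\in B$ is at most $C\mu^{-1}AL\,\psi_{y,AL}(x')$. So (2.17) and (2.18) give
$$\sup_BZ\le C\tau\mu^{-3},\qquad\int_BZ\le C\tau\mu^{-1}AL .$$
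Multiplying these two bounds, we get

$$
\frac1L\int_B|e^{\mu^2\Delta}u(t_2)|^2\le\frac{CA}{n^2}+o(1).\tag{2.19}
$$

*Step 3: high frequencies and the tail.* Write $u(x)-u(x-z)=\int_0^1z\cdot\nabla u(x-\theta z)\,d\theta$. Since $\mu\le AL$, for $x\in B$ we have
$$1\le C(1+|z|^2/\mu^2)\,AL\,\psi_{y,AL}(x-\theta z).$$
Averaging in $z$ against the heat kernel and using Jensen's inequality, we find

$$
\frac1L\int_B|u(t_2)-e^{\mu^2\Delta}u(t_2)|^2\le CA\mu^2\,d(y,t_2,AL).\tag{2.20}
$$

Outside $B$ we have $\psi_{y,L}\le(2/A)\psi_{y,AL}$. Together with (2.18)–(2.20), this yields

$$
e(y,S+\tau,L)\le C\Big[\frac1A+\frac A{n^2}+An\,\tau\,d(y,S+\tau,AL)\Big]+o(1).\tag{2.21}
$$

*Step 4: choice of $\tau$.* By the second bound in (2.18), the inequality
$$\tau\,d(y,S+\tau,AL)\le\frac K{\log(\theta_2/\theta_1)}$$
holds on a subset of $[\theta_1L^2,\theta_2L^2]$ of positive measure. Pick $\tau$ in this subset with $Y(t_2)\le2e(t_2)$, where $Y$ is the function of Lemma 2.3 for $(y,t,r)$. Since $L/2\le\ell(t_2)\le L$, we have $Y(t_2)\le4e(y,t_2,L)$. For large $\Lambda$ we also have $\tau\ge L^{3/2}$. So (2.16) and (2.21) give

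$$
Y(t_2)+C_1\int_{t_2}^t\psi_c\,ds\le C\Big[\frac1A+\frac A{n^2}+\frac{An}{\log(\theta_2/\theta_1)}\Big]+o(1).
$$

Choose $A$, then $n$, then $\theta_1$, and finally $\Lambda$, so that the right-hand side is less than $\min\{\varepsilon_0,\varepsilon/2\}$. By (2.13), $e(y,t,r)\le2Y(t)\le\varepsilon$. $\square$

The last two lemmas yield the following theorem.

**Theorem 2.1.** *There is a constant $K_1$, and for each $\varepsilon\in(0,1)$ a constant $\Lambda=\Lambda(\varepsilon)\ge4$, both independent of the solution, with the following properties. Let $x\in\mathbb R^3$, $r\ge\Lambda$, $t\ge0$ and $\gamma(\sqrt t)\le1/\Lambda$. Put $J=[\max\{t-r^2,0\},t]$. Then:*

(a) *$e(x,s,r)\le K_1$ for all $s\in J$;*

(b) *$\iint_{Q_r(x,t)}|u|^2\le\varepsilon r^3$;*

(c) *if $\rho(x,t)\ge2\Lambda r$, then $\int_{B_r(x)}|u(s)|^2\le\varepsilon r$ for all $s\in J$;*

(d) *$\int_{B_r(c(t))}|u(t)|^2+\int_{t-1}^t\int_{B_r(c(t))}|\nabla u|^2\le K_1r$.*

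*If $u_0=0$, the condition on $\gamma$ holds for every $t\ge0$.*

*Proof.* For $s\in J$ we have $r^2+2s\ge t$, so $(s,r)$ is $\Lambda$-admissible. Lemma 2.4(iii) and Lemma 2.5 with $\varepsilon=\delta$ give $e(x,s,r)\le K$, which is (a).

Fix $\varepsilon'\in(0,1)$. For $\Lambda$ large, Lemmas 2.4(i) and 2.5 give $e(x,s,r)\le\varepsilon'$ whenever $|s-S(x)|\ge\varepsilon'r^2$. The integral in (b) is then at most $2\varepsilon'(1+2K)r^3$. Taking $\varepsilon'$ small proves (b).

In (c) we have $\rho(x,s)\ge\Lambda r$ by Lemma 1.3(ii). Apply Lemma 2.4(ii) if $s\le S(x)+r^2$, and Lemma 2.5 otherwise.

Finally, $S(c(t))\ge t-2M/\lambda$ by Lemma 1.3(i). So (d) follows from Lemma 2.4(iii), with $K_1=2K$, once $\delta\Lambda^2\ge1+2M/\lambda$. $\square$

## 3. On the Regularity and Asymptotic Structure of the Far Field

We now turn Theorem 2.1 into pointwise estimates. Assume (1.6). Let $\eta\in(0,1/4)$, to be fixed below, and set

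$$
\Lambda_*=\Lambda(\varepsilon_*),\qquad\Lambda=\max\{\Lambda_*,\Lambda(\eta^2)\},\qquad R=\max\{\Lambda/\eta,\,4\Lambda_*^2\}.
$$

Until $\eta$ is fixed, constants $C$ are independent of $\eta$, while $C_\eta$ may depend on it.

If the solution starts from rest, let $T$ be any negative number. Otherwise choose $T>0$ with $\gamma(\sqrt T)\le1/\Lambda$. In both cases Theorem 2.1 applies at all times $t\ge T_+:=\max\{T,0\}$. Only such times are considered below, and integrands are taken to be zero before $T_+$. Put

$$
\kappa(t):=(t-T)^{-1/2},\qquad\tilde\rho:=\min\{\rho,1/\kappa\}.
$$

**Lemma 3.1.** *At almost every point $(x,t)$ with $\tilde\rho\ge R$,*

$$
|u|\le C/\tilde\rho,\tag{3.1}
$$

$$
\iint_{Q_r(x,t)}|u|^2\le Cr^3\min\{r/\tilde\rho,\eta\}^2\quad\text{for all }r>0,\tag{3.2}
$$

$$
|u|\le C\big(\rho^{-2}+\kappa+I[|u|^2]\big)\le C\big(\rho^{-2}+\kappa+\eta/\tilde\rho\big).\tag{3.3}
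$$

*Proof.* Suppose only that $\tilde\rho(x,t)\ge R/2$, and take $r=\tilde\rho/(2\Lambda_*)\ge\Lambda_*$. By Lemma 1.3(ii), the cylinder $Q_r(x,t)$ does not meet the balls $B_2(c(s))$, $s\ge0$. It can reach negative times only if the solution starts from rest. In that case the extension of $(u,p)$ by zero is suitable in the cylinder, by Definition 1.1. Theorem 2.1(c) and Lemma 1.2 give $|u|\le C/r$ in $Q_{r/2}(x,t)$. By weak continuity this bound persists at time $t$. So (3.1) holds wherever $\tilde\rho\ge R/2$.

Now let $\tilde\rho(x,t)\ge R$. If $r\le\eta\tilde\rho(x,t)$, then $\tilde\rho\ge\tilde\rho(x,t)/2$ on $Q_r(x,t)$, and (3.2) follows from the bound just proved. If $r\ge\eta\tilde\rho(x,t)$, then $r\ge\Lambda$, and (3.2) is Theorem 2.1(b). Integrating (3.2) in $r$ gives $I[|u|^2]\le C\eta/\tilde\rho$.

Finally, use (2.3) and (2.4) with $t_1=T_+$, and let $\mu\to0$. Theorem 2.1(d) with $r=\Lambda_*$ gives $a\le C$. By Lemma 1.3(iii), the last two terms of (2.4) are then at most $C\rho^{-2}$. The first is at most $CI[|u|^2]$, by (1.3). The heat flow of $u(T_+)$ vanishes if the solution starts from rest. Otherwise it is at most $C\kappa$, by (1.5) and Theorem 2.1(a). This proves (3.3). $\square$

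The main result of the paper is the following.

**Theorem 3.1.** *Assume* (0.3)*. There are constants $R_0$ and $C_0$, depending only on $\mathscr B,V_0,\lambda,M$, with the following property. For every suitable weak solution whose initial value satisfies* (1.6)*, in particular for every $u_0\in L^2+L^3$, there is a time $T_0$ such that for all $t>T_0$:*

(i) *for every $r\ge1$,*
$$\int_{B_r(c(t))}|v(t)|^2+\int_{t-1}^t\int_{B_r(c(t))}|\nabla v|^2\le C_0\,r;$$

(ii) *in the region $|x-c(t)|\ge R_0$, the field $v$ is continuous, is $C^\infty$ in $x$, and satisfies*

$$
|v(x,t)|\le C_0\big(\rho(x,t)^{-2}+t^{-1/2}\big).\tag{3.4}
$$

*The time $T_0$ depends on the solution only through an upper bound for $\gamma$. If $u_0\in L^2$, one may take $T_0=C_0(1+\|u_0\|_2^4)$. If the solution starts from rest, then $T_0=0$ and the term $t^{-1/2}$ is absent.*

*Proof.* Part (i) follows from Theorem 2.1(d) and the bounds on $U$.

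For (ii), we first estimate the contribution of the set $\{\rho<R\}$, where the solution may be singular. Let $\rho(x,t)\ge2R$. By Lemma 1.3(ii), $Q_r(x,t)$ misses this set if $r\le\rho(x,t)/4$. At time $s$ the set lies in $B_{R'}(c(s))$, where $R'=R+V_0R^2$. By Theorem 2.1(d), the integral of $|u(s)|^2$ over that ball is at most $K_1R'$. For $r\ge\rho(x,t)/4$, condition (0.3) shows that the times at which the ball meets $B_r(x)$ lie in an interval of length $C_\eta r$. Therefore

$$
I\big[\mathbf 1_{\{\rho<R\}}|u|^2\big](x,t)\le C_\eta\int_{\rho/4}^\infty r^{-4}dr\le C_\eta\,\rho(x,t)^{-3}.\tag{3.5}
$$

Fix $t_*>T_+$. Let $N\ge1$ be the least number such that

$$
|u|\le N(\rho^{-2}+\kappa)\qquad\text{a.e. in }\{\tilde\rho\ge R,\ T_+<t<t_*\}.
$$

By (3.1), $N$ is finite. Where $R\le\tilde\rho\le2R$, (3.1) also gives $|u|\le C_\eta(\rho^{-2}+\kappa)$.

Consider next a point with $t<t_*$ and $\tilde\rho(x,t)\ge2R$, and set
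$$r_1=\frac{\eta}{N\kappa(t)} .$$
On $Q_{r_1}(x,t)$ we have $\kappa(s)\le2\kappa(t)\le1/R$. Hence every point of this cylinder with $\rho\ge R$ has $\tilde\rho\ge R$. At such a point there are two possibilities.

- If $\rho^{-2}\le\kappa(s)$, then $|u|\le4N\kappa(t)$.
- If $\rho^{-2}>\kappa(s)$, then $\tilde\rho=\rho$ and $|u|\le2N\rho^{-2}$. Since $\rho\ge1/\eta$, (3.3) also gives $|u|\le C\eta/\rho$.

In both cases
$$|u|^2\le C\eta N\rho^{-3}+16N^2\kappa(t)^2 .$$

In the integral defining $I[|u|^2](x,t)$, use this bound and (3.5) for $r\le r_1$, and use (3.2) for $r\ge r_1$. By Lemma 1.3(iv),

$$
\begin{aligned}
I[|u|^2](x,t)&\le C_\eta\rho^{-3}+C\eta N\rho^{-2}+CN^2\kappa^2r_1+\frac{C\eta^2}{r_1}\\
&\le(C_\eta+C\eta N)(\rho^{-2}+\kappa).
\end{aligned}
$$

Inserting this in (3.3), we obtain $N\le C_\eta+C\eta N$. Fix $\eta$ so that $C\eta\le1/2$. Then $N$ is bounded independently of $t_*$, of $T$ and of the solution. Thus

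$$
|u|\le C\big(\rho^{-2}+(t-T)^{-1/2}\big)\qquad\text{a.e. where }\tilde\rho\ge R .\tag{3.6}
$$

If the solution starts from rest, let $T\to-\infty$. Otherwise take $T_0=2T+2R^2$, so that $t-T\ge t/2\ge R^2$ for $t\ge T_0$. When $u_0\in L^2$, we may choose $T=1+\Lambda^2\|u_0\|_2^4$.

Put $R_0=1+2R+4V_0R^2$. By Lemma 1.3(ii), $|x-c(t)|\ge R_0$ implies $\rho>2R$, and there $u=v$. This proves (3.4) almost everywhere.

By Serrin's theorem [24], a locally bounded weak solution is $C^\infty$ in $x$, with locally bounded spatial derivatives. Weak continuity in time then makes $v$ continuous in the region considered. So (3.4) holds at every point. $\square$

To describe the leading term, define $f_i(t):=\langle g(t),e_i\rangle$. By (2.1) and Theorem 3.1(i), $|f|\le C$ for $t>T_0$.

The vector $f$ has a physical meaning. For a regular flow, let $\mathcal F$ be the force that the body exerts on the liquid. Testing (0.1) with $\Pi_te_i$ gives

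$$
\mathcal F_i=f_i+\frac d{dt}\int_{\Omega(t)}v\cdot\Pi_te_i .
$$

For a weak solution we take this identity as the definition of $\mathcal F$. The integral is bounded in time, so $f$ and $\mathcal F$ have the same long-time averages.

**Theorem 3.2.** *Under the assumptions of Theorem 3.1, let $t>2T_0$ and $|x-c(t)|\ge R_0$. Then*

$$
\Big|v(x,t)-\int_{t_1}^t\Gamma(x-c(s),t-s)f(s)\,ds\Big|\le C\Big(\frac{\log(1+\rho)}{\rho^3}+t^{-1/2}\Big),\tag{3.7}
$$

*with $t_1=t/2$. If the solution starts from rest,* (3.7) *holds with $t_1=0$ and without the term $t^{-1/2}$.*

*Proof.* Let $\mu\to0$ in (2.3). The heat flow of $u(t_1)$ is zero if $t_1=0$. Otherwise it is $O(t^{-1/2})$, by (1.5) and Theorem 2.1(a).

By (2.1),
$$(m,\varphi)=O(D^{-3}),\qquad(m,\varphi_s)=O(D^{-5}),\qquad\langle g,\varphi\rangle=f(s)\cdot\varphi(c(s),s)+O(D^{-4}).$$
The term containing $f$ gives the integral in (3.7). By Lemma 1.3(iii), the other terms contribute $O(\rho^{-3})$.

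For the nonlinear term, (3.6) gives on $(t_1,t)$
$$|u|^2\le\mathbf 1_{\{\rho<R\}}|u|^2+C\rho^{-4}+C/t,$$
where the last summand is absent if the solution starts from rest. The first two summands are estimated by (1.3), (3.5) and Lemma 1.3(iv). The third contributes at most $Ct^{-1}\int_{t_1}^t(t-s)^{-1/2}ds\le Ct^{-1/2}$. $\square$

For a body whose mean motion is rectilinear, these estimates take the classical form. Let
$$E_\lambda(z)=\int_0^\infty\Gamma(z+\lambda\tau e_1,\tau)\,d\tau$$
be the steady Oseen tensor, and let $\mathsf w$ be as in (0.2).

**Corollary 3.1.** *Under the assumptions of Theorem 3.1, suppose that $|c(t)-\lambda te_1|\le M/2$, and let $|z|\ge R_0+M$. Then*

$$
|v(z+\lambda te_1,t)|\le\frac C{(1+|z|)(1+|z|+z_1)}+\frac C{\sqrt t}\qquad(t>T_0),
$$

*where the last term is absent if the solution starts from rest. If $t_n\to\infty$ and $t_n^{-1}\int_{T_0}^{t_n}f\,dt\to\bar f$, then*

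$$
\limsup_{n\to\infty}\Big|\frac1{t_n}\int_{2T_0}^{t_n}v(z+\lambda te_1,t)\,dt-E_\lambda(z)\bar f\Big|\le C\,\frac{\log(1+\mathsf w(z))}{\mathsf w(z)^{3/2}} .
$$

*Proof.* For $\tau\ge0$ put $\zeta=|z+\lambda\tau e_1|$. Then $|z|\le\zeta+\lambda\tau$. Also $|z|(|z|+z_1)\le2\zeta^2$. Indeed, $\zeta\ge|z|$ if $z_1\ge0$, while $|z|(|z|+z_1)\le z_2^2+z_3^2$ if $z_1<0$. Hence $\mathsf w(z)\le C(1+\zeta^2+\tau)$, and so
$$\mathsf w(z)\le C\rho(z+\lambda te_1,t)^2 .$$
The first assertion now follows from (3.4).

By Lemma 1.3(iii), replacing $c(s)$ by $\lambda se_1$ in (3.7) causes an error $O(\rho^{-3})$. The integral there becomes
$$\int_0^{t-t_1}\Gamma(z+\lambda\tau e_1,\tau)f(t-\tau)\,d\tau .$$
The kernel is integrable in $\tau$, and $f$ is bounded. Averaging in $t$ and using dominated convergence gives the second assertion. $\square$

The constants in Theorem 3.1 do not depend on the initial value. They therefore also bound flows that exist for all time, whether these are steady, periodic or neither.

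**Corollary 3.2.** *Let* (0.3) *hold on $\mathbb R$, and let $s$ range over $(-\infty,t]$ in* (0.4)*. Let $(v,p)$ satisfy Definition 1.1 on the whole time axis, with the initial condition omitted. Suppose that $u(t)$ is bounded in $L^2+L^q$ for some $q\in[2,3)$. Then, for all $t\in\mathbb R$, the bound in Theorem 3.1*(i) *holds, and*
$$|v(x,t)|\le C_0\,\rho(x,t)^{-2}\qquad\text{for }|x-c(t)|\ge R_0 .$$

*Proof.* By Lebesgue's differentiation theorem, almost every $t_0$ can serve as the initial time in Definition 1.1. The corresponding function $\gamma(r)$ is at most a constant times $r^{-1}+r^{2-6/q}$, uniformly in $t_0$. Apply Theorem 3.1 from $t_0$, and let $t_0\to-\infty$. $\square$

Steady flows past a translating body belong to this class, and their leading term is $E_\lambda(z)\bar f$ with $\bar f\ne0$ [2, 9, 10]. The rate $\rho^{-2}$ therefore cannot be improved.
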